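\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\ep{\varepsilon}
\def\K{\mathcal K}
\def\Id{\mathrm{Id}}

\title{\Large\bf Stable periodic solutions of the $N$-body problem with arbitrary masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $N\ge3$ and all positive masses, the Newtonian $N$-body problem is shown to have periodic solutions which are elliptic and KAM stable. The solutions are planar and their stability holds for perturbations in space. The proof adds the bodies one at a time, through a resonance whose monodromy matrix is a shear.
\end{abstract}

\noindent{\footnotesize\textbf{AMS-Subject Classification}. 70F10, 37J25, 37J40.}

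\section{Introduction}

Many periodic solutions of the $N$-body problem have been constructed, but few are known to be stable. The existence of stable ones is the second of the four questions in Montgomery's book \cite{Mon}, and it can be asked for linear, KAM or Lyapunov stability. As far as we know, even linear stability has been obtained for $N\ge4$ only under restrictions on the masses. Moeckel \cite{Moe} found linearly stable relative equilibria with one dominant mass. Kudryavtseva \cite{Kud} gave stability conditions for periodic motions of planets and satellites with small masses. For three bodies there are also the lunar solutions, see \cite{Mey}, and the figure eight \cite{Rob07,KS}.

The continuation theorems of Meyer \cite{Mey} allow arbitrary masses, but they start from a relative equilibrium and inherit its instability. This is a serious limitation, since Moeckel has conjectured that a stable relative equilibrium must have a dominant mass \cite[Problem 15]{ACS}. Roberts \cite{Rob99} proved instability for $N\ge24306$ equal masses, and Hu and Wu \cite{HW} have recently proved the conjecture for $N=4$. In another direction, F\'ejoz has announced the existence of invariant tori for arbitrary masses, see \cite{BFM}. That statement concerns quasi-periodic motions.

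We consider the equations
\begin{equation}\label{nb}
\ddot q_j=\sum_{i\ne j}m_i\frac{q_i-q_j}{|q_i-q_j|^3},\qquad q_j\in\mathbb R^3,\quad j=1,\dots,N,
\end{equation}
with the centre of mass at the origin. Solutions are always free of collisions. The following result answers the question in the linear and in the KAM sense, with no restriction.

\begin{theorem}\label{main}
Let $N\ge3$ and let $m_1,\dots,m_N$ be any positive masses. Then \eqref{nb} has infinitely many periodic solutions, distinct modulo isometries, rescalings and time shifts, which are planar and have non-zero angular momentum, and which are elliptic and KAM stable as solutions of the spatial problem.
\end{theorem}

To explain the terminology, fix the energy and the angular momentum vector, and take the quotient by the rotations about this vector. A periodic solution which is not a relative equilibrium becomes a closed orbit. Its return map is symplectic and acts on a section of dimension $6N-12$. The solution is \emph{elliptic} if all the multipliers of this map lie on the unit circle and differ from $\pm1$. It is \emph{KAM stable} if, in addition, they have no resonance of order at most four and the matrix of first Birkhoff coefficients is non-singular. The multipliers are then simple, so the solution is linearly stable. Moreover, by the KAM theorem \cite[Section 6.3]{AKN}, the invariant Lagrangian tori of the return map have Lebesgue density one at the fixed point. These properties do not imply Lyapunov stability, and that form of the question remains open.

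Our setting resembles that of Boscaggin and Ortega \cite{BO}. They studied periodic perturbations of the planar Kepler problem, whose monodromy matrix is the shear
\begin{equation}\label{shear}
P_*=\begin{pmatrix}\Id&\mathsf T\\0&\Id\end{pmatrix},\qquad \mathsf T=\begin{pmatrix}\tau&0\\0&0\end{pmatrix},\quad\tau\ne0.
\end{equation}
They observed that, near $P_*$, multipliers can leave the unit circle only along the real line. Ellipticity is then decided by a trace and a determinant, and hence by signs in the Hessian of an averaged potential.

The same matrix occurs in \eqref{nb}. Take a periodic solution of $N$ bodies and add a body at a distance of order $\ep^{-2}$. We look for solutions whose period modulo rotations stays bounded as $\ep\to0$. The new body hardly moves during one period, and the inner system has to precess with it, much as the Moon keeps one face towards the Earth. In the limit, the two new planar degrees of freedom have the monodromy \eqref{shear}. The number $\tau$ measures how the precession of the inner system depends on its angular momentum, and the identity block corresponds to the eccentricity of the new body. The averaged potential is, to leading order, a single multipole moment of the inner solution. The main task is to show that the new solution again satisfies all the hypotheses, so that the construction can be repeated.

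Section \ref{s2} contains a criterion for ellipticity, similar to that of \cite{BO} but in any dimension, which also gives the Birkhoff coefficients. Coordinates are introduced in Section \ref{s3} and a body is added in Section \ref{s4}. Theorem \ref{main} is proved by induction in Section \ref{s5}, and the initial case of three bodies is computed in Section \ref{s6}. The Appendix justifies the changes of coordinates.

\section{A property of perturbed shears}\label{s2}

All functions are real analytic. A complex canonical variable $z_j$ has action $I_j=|z_j|^2$ and angle $\arg z_j$. We write $f\asymp\ep^j$ if $f/\ep^j$ has a finite non-zero limit as $\ep\to0$. A vector $\sigma\in\mathbb R^d$ is \emph{non-resonant up to order $D$} if $\langle n,\sigma\rangle\notin\mathbb Z$ for all $n\in\mathbb Z^d$ with $0<|n|=\sum|n_j|\le D$.

Consider a Hamiltonian which is $2\pi$-periodic in time and depends on a parameter $c$, the momentum of a cyclic angle. Suppose that for $c=0$ it has an elliptic $2\pi$-periodic solution without resonances up to order four. The Floquet and Birkhoff transformations bring it to the form $a(c,I)+O(|z|^5)$. The derivatives at the origin
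$$
\rho=\partial_ca,\qquad\sigma=\partial_Ia,\qquad\mathcal B=\partial^2_{(c,I)}a
$$
will be called the \emph{rotation number}, the \emph{exponents} and the \emph{torsion}. The cyclic angle increases by $2\pi\rho$ in one period and the multipliers are $e^{\pm2\pi i\sigma_j}$. The entries of $\mathcal B$ are the derivatives of $\rho$ and $\sigma$ with respect to $c$ and the Birkhoff coefficients of the period map, so they do not depend on the coordinates. The torsion is \emph{regular} if
$$
\partial_c^2a\ne0,\qquad\det\partial_I^2a\ne0,\qquad\det\mathcal B\ne0.
$$

Let $\varphi$ be an angle with momentum $y$, let $z\in\mathbb C^d$ and $\delta=\ep^s$. We study a family
\begin{equation}\label{model}
\K=\rho c+\langle\sigma,I\rangle+\tfrac12Q(y,c,I)+Y(z)+\delta^4V(\varphi)
+O\big((\delta+|z|+|y|^{1/2}+|c|^{1/2})^5\big).
\end{equation}
Here $Q$ is a quadratic form and $Y$ is a quartic form with zero mean over the angles of $z$. The remainder may depend on all the variables and is $2\pi$-periodic in $t$. All the data depend continuously on $\ep>0$, and the bounds are uniform on a fixed complex neighbourhood of $\{y=z=c=0\}$. We assume:
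\begin{itemize}
\item[(H1)] $\operatorname{dist}(\langle n,\sigma\rangle,\mathbb Z)\ge\ep^8$ for $0<|n|\le4$;
\item[(H2)] as $\ep\to0$, $\tau:=\partial_y^2(Q/2)\to\tau_0\ne0$ and $V\to V_0\cos(k\varphi-\alpha)$, with $V_0\ne0$ and $k\ge1$.
\end{itemize}
Completing the square, we write
$$
Q=\tau\,(y+\ell(c,I))^2+\hat Q(c,I).
$$
Quadratic forms will be identified with their matrices.

\begin{proposition}\label{pend}
There is a number $b$, depending only on $d$, such that the following holds if $s>b$ and $\ep$ is small. For $c=0$ the system \eqref{model} has a $2\pi$-periodic solution, continuous in $\ep$, along which $y,z$ tend to zero and $\varphi$ tends to a constant as $\ep\to0$. It is elliptic and non-resonant up to order four. Its rotation number, exponents and torsion are
$$
\rho+O(\delta^3\ep^{-b}),\qquad(\sigma,\delta^2\omega)+O(\delta^3\ep^{-b}),\qquad
\begin{pmatrix}\hat Q&0\\0&g\end{pmatrix}+O(\delta\ep^{-b}),
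$$
where $\omega$ and $g$ have non-zero limits. If $\K$ is invariant under a simultaneous change of sign of some of the $z_j$, these vanish along the solution.

If the pair $(\varphi,y)$ is absent and (H1) holds, the same is true with $\hat Q=Q$ and without $\omega$ and $g$.
\end{proposition}

\begin{proof}
We write $O^*(\delta^j)$ for $O(\delta^j\ep^{-b})$, where $b$ may increase a fixed finite number of times. Put $z=\delta\zeta$, replace $y,c$ by $\delta^2y,\delta^2c$ and divide the Hamiltonian by $\delta^2$. With $I_j=|\zeta_j|^2$ it becomes, on a fixed complex domain,
$$
\rho c+\langle\sigma,I\rangle+\delta^2\big(\tfrac12Q+Y+V\big)+O(\delta^3).
$$
By (H1), one Birkhoff step removes $Y$ with an error $O^*(\delta^4)$.

Choose a critical point $\varphi_*$ of $V$, continuous in $\ep$, with $\tau V''(\varphi_*)>0$. The time-one flow of $(\varphi-\varphi_*)\ell$ removes $\ell$ and preserves $c$ and $I$. The function $\frac\tau2y^2+V$ has one degree of freedom, so near its centre there is an analytic canonical variable $v$ in which it equals $G(|v|^2)$. Put $\omega=G'(0)$ and $g=G''(0)$. The limit is a pendulum, and so $\omega^2\to k^2|\tau_0V_0|$ and $g\to-k^2\tau_0/8$. We arrive at
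\begin{equation}\label{form}
\rho c+\langle\sigma,I\rangle+\delta^2\big(\tfrac12\hat Q(c,I)+G(|v|^2)\big)+O^*(\delta^3).
\end{equation}
All the estimates below are uniform for $c$ in a fixed complex disc.

Up to $O^*(\delta^3)$, the period map multiplies $\zeta_j$ by $e^{2\pi i(\sigma_j+O(\delta^2))}$ and $v$ by $e^{2\pi i\delta^2G'(|v|^2)}$. Divide the fixed point equations by these factors minus one. By (H1) we obtain equations $\zeta=O^*(\delta^3)$, $v=O^*(\delta)$ with analytic right-hand sides. By Cauchy estimates they define a contraction of a fixed ball. Hence there is a unique periodic solution in this ball, and along it
$$
\zeta,\ \dot\zeta,\ \dot v=O^*(\delta^3),\qquad v=O^*(\delta).
$$
Uniqueness gives the continuity in $\ep$ and the assertion on symmetries. Translating this solution to the origin preserves the form \eqref{form} and removes the linear terms.

The monodromy matrix is now $S_0+O^*(\delta^3)$, where $S_0$ is the product of the rotations by the angles $2\pi(\sigma_j+O(\delta^2))$ and $2\pi\delta^2\omega$. The first $2d$ eigenvalues of $S_0$ are at distance at least $\ep^8$ from each other and from $1$. They persist as simple eigenvalues. For real $c$ they stay on the unit circle, because the spectrum is symmetric with respect to it. A symplectic change $\Id+O^*(\delta^3)$ diagonalizes this part and splits off a $2\times2$ block $S_1$ with
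\begin{equation}\label{trdet}
2-\operatorname{tr}S_1=\det(S_1-\Id)=4\pi^2\delta^4\big(\omega^2+O^*(\delta)\big).
\end{equation}
For real $c$ this number is small and positive, so $S_1$ is elliptic. Since $\delta^{-2}(S_1-\Id)$ is $O^*(\delta)$-close to the generator of a non-trivial rotation, $S_1$ is diagonalized by a linear symplectic change $\Id+O^*(\delta)$ of $v$. The Floquet transformation is the product of this constant change and a periodic map $\Id+O^*(\delta^3)$. The variable $v$ enters \eqref{form} with the factor $\delta^2$. Therefore the form \eqref{form} is preserved again, and the quadratic part becomes constant and diagonal.

The cubic terms are $O^*(\delta^3)$, because the explicit part of \eqref{form} has none. All the divisors of order at most four are bounded below by a multiple of $\delta^2$. Removing the cubic terms thus changes the quartic ones by $O^*(\delta^4)$. Finally, the terms of degree zero and four are replaced by their averages. The resulting normal form agrees with that of the explicit part of \eqref{form} up to $O^*(\delta^3)$, and by Cauchy estimates so do its derivatives in $c$. Undoing the scaling divides the torsion by $\delta^2$ and gives the statement. If $(\varphi,y)$ is absent, we omit the steps concerning $v$.
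\end{proof}

\begin{remark}
Formula \eqref{trdet} plays the role of the trace and determinant conditions of \cite{BO}. At the critical points with $\tau V''<0$ its sign is reversed and a pair of multipliers is real.
\end{remark}

\section{Coordinates for a distant body}\label{s3}

We identify $\mathbb R^3$ with $\mathbb C\times\mathbb R$ and denote by $\varrho$ the reflection in the horizontal plane. Let $\mathcal M_N$ be the set of states of \eqref{nb} whose angular momentum is vertical, with vertical component $C>0$. It is an invariant symplectic manifold of dimension $6N-8$. The function $C$ generates the rotations about the vertical axis, and the energy is denoted by $H_N$.

A horizontal solution in $\mathcal M_N$ is \emph{$(T,\rho)$-periodic} if it is not a relative equilibrium and
$$
q_j(t)=e^{2\pi i\rho t/T}\,\tilde q_j(t),\qquad\tilde q_j(t+T)=\tilde q_j(t).
$$
A tilde will always refer to this rotating frame. Let $E_*$ and $C_*$ be the values of $H_N$ and $C$. On the energy level we can take as time an angle along the reduced closed orbit. This gives a periodic Hamiltonian with $d=3N-6$ degrees of freedom and the parameter $c=C-C_*$. In the elliptic non-resonant case, the exponents $\sigma$ and the torsion $\mathcal B$ are thus defined as in Section \ref{s2}.

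\begin{lemma}\label{normal}
Near an elliptic $(T,\rho)$-periodic solution, non-resonant up to order four, a neighbourhood in $\mathcal M_N$ of its orbit under rotations is covered by canonical coordinates $(\theta,A;\psi,C;u)$, with $\theta,\psi$ angles and $u\in\mathbb C^d$. Rotations act by translation of $\psi$, the reflection acts by $u_j\mapsto\pm u_j$, and
$$
H_N=h(A,C,I)+O(|u|^5),\qquad I_j=|u_j|^2.
$$
On the torus of the given solution $u=0$, $q_j=e^{i\psi}\tilde q_j(\theta/\nu)$ and $\partial_Ah=\nu:=2\pi/T$.
\end{lemma}

The proof is in the Appendix. Define $a(C,I;E)$ by $h(-a,C,I)=E$. At $(C_*,0;E_*)$,
\begin{equation}\label{ader}
\partial_Ca=\rho,\qquad\partial_Ia=\sigma,\qquad\partial^2_{(C,I)}a=\mathcal B,\qquad\partial_Ea=-1/\nu.
\end{equation}

Now add a body of mass $m$ to $N\ge2$ bodies of total mass $M$. Let $X$ and $q_j$ be the positions relative to the centre of mass of the first $N$ bodies. The angular momentum of these $N$ bodies will be denoted by $C_1$. The energy is the sum of $H_N$, a Kepler Hamiltonian for $X$, and
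\begin{equation}\label{W}
W=-m\sum_{l\ge2}\sum_{j=1}^Nm_j\frac{|q_j|^l}{|X|^{l+1}}P_l\big(\cos\angle(q_j,X)\big),
\end{equation}
where $P_l$ are the Legendre polynomials.

For the planar Kepler problem we use the Poincar\'e coordinates $(\lambda,\Lambda,\xi)$, which are analytic near circular orbits \cite[Proposition 3.1]{BO}. Here $\lambda$ is the mean longitude and $-\arg\xi$ is the longitude of the pericentre. The angular momentum is $G=\Lambda-\Gamma$, with $\Gamma=|\xi|^2$. The energy is $K(\Lambda)=-\kappa/(2\Lambda^2)$ and the semi-major axis is $r_0\Lambda^2$, where $\kappa,r_0>0$ depend on the masses. We use the scaled variables
$$
L=\ep\Lambda,\qquad\hat\xi=\ep^{1/2}\xi,\qquad\hat\Gamma=\ep\Gamma.
$$
In them, the part of the Poisson bracket involving $(\lambda,L,\hat\xi)$ carries a factor $\ep$.

The next lemma, also proved in the Appendix, is Jacobi's elimination of the node in a regular form, compare \cite{CP}.

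\begin{lemma}\label{node}
A state $\mathsf v\in\mathcal M_N$, the variables $(\lambda,\Lambda,\xi)$ and a small $w\in\mathbb C$ are local canonical coordinates on $\mathcal M_{N+1}$. With $Z=|w|^2$,
$$
H_{N+1}=H_N(\mathsf v)+\ep^2K(L)+W,\qquad C=C_1+\Lambda-\Gamma-Z.
$$
The reflection acts by $(\mathsf v,w)\mapsto(\varrho\mathsf v,-w)$. The angle $\iota$ between the inner and the outer angular momenta satisfies
\begin{equation}\label{inc}
\cos\iota=1-Z\Big(\frac1{C_1}+\frac1G\Big)+\frac{Z^2}{2C_1G}.
\end{equation}
The function $W$ is analytic in $(\mathsf v,\lambda,L,\hat\xi,w,\ep)$ near $L=1$, $\hat\xi=w=\ep=0$. The term of index $l$ in \eqref{W} is divisible by $\ep^{2l+2}$, and it is a trigonometric polynomial of degree at most $l$ in the angle of a rotation applied to $\mathsf v$ alone.
\end{lemma}

We shall also need a classical average. Let $\mathbf n=X/|X|$ and let $\Pi$ be the orthogonal projection on the plane of the outer ellipse. Integration with respect to the true anomaly gives
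\begin{equation}\label{avg}
\big\langle|X|^{-3}\,\mathbf n\otimes\mathbf n\big\rangle_\lambda=\frac{\Pi}{2r_0^3\Lambda^3G^3}.
\end{equation}

\section{Continuation from a resonant torus}\label{s4}

The following definition collects the properties that will be carried through the induction. Let $D\ge4$. A $(T,\rho)$-periodic solution of the $N$-body problem is \emph{admissible of order $D$} if
$$
\rho=\frac pk,\qquad p=2^{N-2},\qquad k\ge D\ \text{ odd},
$$
and
\begin{itemize}
\item[(A1)] it is elliptic and $k\sigma$ is non-resonant up to order $D$;
\item[(A2)] its torsion is regular;
\item[(A3)] $\displaystyle\int_0^T\sum_jm_jq_j^k\,dt\ne0$ \ and \ $\displaystyle\int_0^T\sum_jm_j\tilde q_j^{\,2}\,dt\ne0$.
\end{itemize}
The powers in (A3) are powers of complex numbers. Note that (A1) implies the same non-resonance for $\sigma$.

\begin{proposition}\label{step}
There is $D_0\ge7$, depending only on $N$, with the following property. Take an admissible solution $q$ of order $D_0$ and a mass $m>0$. For small $\ep>0$ the problem with masses $m_1,\dots,m_N,m$ has an elliptic $(T',\rho')$-periodic solution with regular torsion, depending continuously on $\ep$. We have $0<\rho'\asymp\ep^3$, and the exponents $\sigma'=(\sigma'_u,\sigma'_\xi,\sigma'_w,\sigma'_0)\in\mathbb R^d\times\mathbb R^3$ satisfy
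\begin{equation}\label{newexp}
\sigma_u'=k\sigma+\beta\rho'+o(\ep^3),\qquad
\sigma_w'-\rho'\asymp\ep^6,\qquad\sigma_\xi'-\rho'\asymp\ep^7,\qquad\sigma_0'\asymp\ep^{k+1}
\end{equation}
for a constant $\beta\in\mathbb R^d$. Let $q_j'$ and $X$ be the inner and outer positions. As $\ep\to0$, $T'\to kT$ and, uniformly over one period, $\ep^2\tilde X\to r_0$ and $\tilde q_j'\to e^{i\alpha}q_j$ for some $\alpha\in\mathbb R$.
\end{proposition}

\begin{proof}
\emph{Reduction.} We combine the coordinates of Lemmas \ref{normal} and \ref{node}. Put $\phi=\psi-\lambda$ and replace $\xi,w$ by $\xi e^{i\lambda},we^{i\lambda}$. Then $\phi$ is conjugate to $C_1$, and $\lambda$ is cyclic and conjugate to $C$. With
$$
x=C_1-C_*,\qquad c=C-C_*-\ep^{-1},\qquad\hat c=\ep c
$$
we have
\begin{equation}\label{L}
L=1+\hat c-\ep x+\hat\Gamma+\ep Z.
\end{equation}
On the energy level $E_*+\ep^2K(1)$ we solve for $A=-\K$. Then $\K$ is the Hamiltonian of the system with time $\theta$. We write $\K=\K^0+\mathcal W$, where $\K^0$ is the solution obtained when $W$ is omitted. It does not depend on $\phi$, and
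$$
\K^0=a(C_*+x,I;E')+O(|u|^5),\qquad E'=E_*-\ep^2\big(K(L)-K(1)\big).
$$

Let $\mathcal A$ be the class of functions whose $j$-th Fourier coefficient in $\phi$ is divisible by $\ep^{\max(6,\,2|j|+2)}$, for every $j$. Products and brackets with functions independent of $\phi$ preserve $\mathcal A$. The product and the bracket of two elements of $\mathcal A$ belong to $\ep\mathcal A$. By Lemma \ref{node}, $W\in\mathcal A$. Expanding the implicit equation for $A$ in powers of $\ep$, we get $\mathcal W\in\mathcal A$ and
$$
\mathcal W\equiv W/\nu\pmod{\ep\mathcal A}\qquad\text{at }x=0,\ u=0,
$$
where $W$ is evaluated on the torus of the given solution.

\medskip
\emph{Averaging over the inner motion.} Give weight one to $\ep,u,\hat\xi,w$ and weight two to $x,\hat c$. Then $\K^0$ is the sum of a constant, $\rho x+\langle\sigma,I\rangle$, and terms of weight at least three. A bracket lowers the weight by at most two. We apply the Birkhoff procedure to $\mathcal W$, by increasing weight up to $3k+3$. It removes every monomial containing $e^{i(l\theta+j\phi)}u^{n_1}\bar u^{n_2}$ with
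$$
l+j\rho+\langle n_1-n_2,\sigma\rangle\ne0.
$$
Only finitely many $(j,n_1,n_2)$ occur at each weight, so there are no small divisors.

The generators $\chi$ are $\varrho$-invariant and belong to $\mathcal A$. Hence $\K^0$ is untouched and $\mathcal W$ stays in $\mathcal A$. Modulo $\ep\mathcal A$, the change of $\mathcal W$ is $\partial_\theta\chi+\{\chi,\K^0|_{\ep=0}\}$. At $x=0$, $u=0$ this equals $(\partial_\theta+\rho\partial_\phi)\chi$. Consequently, at $x=0$, $u=0$, \emph{the harmonics with $l+j\rho=0$ remain those of $W/\nu$ modulo $\ep\mathcal A$.}

By (A1), a remaining monomial of degree at most four in $u$ has $n_1=n_2$. Then $k$ divides $j$, because $p$ and $k$ are coprime. Thus
\begin{equation}\label{nf}
\K=a(C_*+x,I;E')+\ep^6F+\ep^{2k+2}U+O(|u|^5)+\mathcal R,
\end{equation}
where $\mathcal R$ has weight greater than $3k+3$. The functions $F$ and $U$ depend on $u$ only through $I$ and are even in $w$. The function $F$ does not depend on $\theta,\phi$, and $U$ depends on them only through $k\phi-p\theta$, with zero mean.

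The highest harmonic of $P_k(\cos\vartheta)$ is $2^{1-2k}\binom{2k}k\cos k\vartheta$. So, when $\ep$ and all the weighted variables vanish,
\begin{equation}\label{U0}
U=-\frac{2^{1-2k}\binom{2k}{k}m}{\nu r_0^{k+1}}\,
\operatorname{Re}\Big(e^{i(k\phi-p\theta)}\,\frac1T\int_0^T\sum_jm_jq_j^k\,dt\Big).
\end{equation}
This is not identically zero, by (A3).

\medskip
\emph{Averaging over the outer motion.} Let $\mathcal D$ be the derivative along the simultaneous rotation of $\hat\xi$ and $w$. Let $\chi$ be a function of the same kind as $F$. It commutes with $x$ and $I$, and $\{\chi,L\}=\ep\mathcal D\chi$ by \eqref{L}. Its bracket with the first term of \eqref{nf} is therefore $\ep^3f\,\mathcal D\chi$, where $f(x,I,L,\ep)$ equals $\kappa/\nu$ at the reference point. Hence a generator $\ep^{j-3}\chi$ replaces the term of order $\ep^j$ in $\ep^6F$ by its $\mathcal D$-average, with errors of order $\ep^{j+1}$.

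We do this for $j=6,\dots,3k+3$. These transformations preserve $x$ and $I$, commute with the translations of $\phi$, and are $O(\ep^3)$-close to the identity. They keep \eqref{nf} and \eqref{U0} valid.

Now $F$ is $\mathcal D$-invariant and even in $w$. It is the sum of a function $F_0$ of the actions and of a part with zero mean, whose lowest terms are multiples of $\hat\xi^2\bar w^2$ and its conjugate. We use $L$ as a variable instead of $\hat c$ and put
$$
\mathcal N=a(C_*+x,I;E')+\ep^6F_0(x,I,L,\hat\Gamma,Z,\ep).
$$
At $x=I=\ep=0$, the Taylor coefficients of $F_0$ up to order two are those of the mean of $\ep^{-6}W/\nu$ over $\theta$, $\psi$ and $\lambda$. The inner solution is planar. So the mean of $\sum m_j|q_j|^2P_2$ over $\theta,\psi$ is $\frac14\mathcal I\,(1-3(\mathbf j\cdot\mathbf n)^2)$, where $\mathcal I>0$ is its mean moment of inertia and $\mathbf j$ is the unit normal to its plane. By \eqref{avg} and \eqref{inc}, at $L=1$ and with $\zeta=Z/C_*$,
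\begin{equation}\label{F0}
F_0=-b_0\,\frac{3(1-\zeta)^2-1}{(1-\hat\Gamma)^3}+\dots
=-b_0\big(2+6\hat\Gamma-6\zeta+12\hat\Gamma^2-18\hat\Gamma\zeta+3\zeta^2+\dots\big),
\end{equation}
where $b_0=m\mathcal I/(8\nu r_0^3)$. In particular $\partial_Z^2F_0\ne0$ and $\det\partial^2_{(\hat\Gamma,Z)}F_0\ne0$.

\medskip
\emph{The exponents.} Let $\tau_*=\partial_C^2a$, which is non-zero by (A2). We regard $\mathcal N$ as a function of the unscaled actions $(x,I,\Lambda,\Gamma,Z)$. At $c=I=\Gamma=Z=0$, its derivative with respect to $x$ at fixed $C$ is $(\partial_x-\partial_\Lambda)\mathcal N$. By \eqref{ader} this equals $\rho$ at a unique small value
$$
x_0=\frac{\kappa}{\nu\tau_*}\,\ep^3+O(\ep^4).
$$
At this point, by \eqref{ader} and \eqref{F0},
\begin{equation}\label{freq}
\begin{gathered}
\partial_\Lambda\mathcal N=\frac\kappa\nu\,\ep^3+O(\ep^4),\qquad
\partial_I\mathcal N=\sigma+x_0\,\partial_C\partial_Ia+O(\ep^4),\\
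\partial_Z\mathcal N\asymp\ep^6,\qquad\partial_\Gamma\mathcal N\asymp\ep^7.
\end{gathered}
\end{equation}

Substitute $\theta=kt$, $\phi=\varphi+pt$ and $x=x_0+y$, and put $z=(u,\xi,w)$ and $\delta=\ep^{(k+1)/2}$. Up to a constant, the new Hamiltonian $k\K-px$ has the form \eqref{model}. Indeed $\delta^4=\ep^{2k+2}$ and $\ep^{3k+3}\le\delta^5$, and returning to the unscaled $\xi$ and $c$ only improves the bounds. The form $Q$ is $k$ times the Hessian of $\mathcal N$ in the variables $(y,c,I,\Gamma,Z)$. The coefficients of $c$, $I$, $\Gamma$ and $Z$ are respectively
$$
k\,\partial_\Lambda\mathcal N,\qquad k\,\partial_I\mathcal N,\qquad
k\,(\partial_\Lambda+\partial_\Gamma)\mathcal N,\qquad k\,(\partial_\Lambda+\partial_Z)\mathcal N.
$$

Condition (H1) follows from (A1) for the combinations which involve $u$, since $k\partial_I\mathcal N\to k\sigma$. The other combinations are of exact order $\ep^3$ or $\ep^6$, by \eqref{freq}. Condition (H2) follows from \eqref{U0}, with $\tau_0=k\tau_*$.

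Choose $D_0$ so that $k\ge D_0$ implies $(k+1)/2>b+18$, where $b$ is the constant of Proposition \ref{pend} in dimension $d+2$. That proposition gives an elliptic $(T',\rho')$-periodic solution. It is fixed by $\varrho$, and hence horizontal. The estimates \eqref{newexp} follow from \eqref{freq}, with $\beta=\partial_C\partial_Ia/\tau_*$.

Along the solution $x,u,\hat\xi\to0$, $L\to1$, $\dot\theta\to\nu$, $\dot\lambda=O(\ep^3)$, and $\varphi$ tends to a constant. Starting at $\theta=\lambda=0$, we obtain the assertions on $T'$, $\tilde X$ and $\tilde q_j'$.

\medskip
\emph{The torsion.} Consider the Hessian of $\mathcal N$ in the variables $(x,I;L;\hat\Gamma,Z)$. Divide the row of $L$ by $\ep^2$ and the last two rows by $\ep^6$. As $\ep\to0$ this matrix tends to a block triangular one, with the non-singular diagonal blocks
$$
\mathcal B,\qquad-3\kappa/\nu,\qquad\partial^2_{(\hat\Gamma,Z)}F_0.
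$$
On the hyperplane $c=0$ we eliminate $\hat\Gamma$ by \eqref{L}, and the same argument gives the blocks $\mathcal B$, $-3\kappa/\nu$ and $\partial_Z^2F_0$. On the plane $I=\Gamma=Z=0$ it gives $\tau_*$ and $-3\kappa/\nu$.

In the unscaled variables, the determinants of $Q$ and of these two restrictions are therefore of exact orders $\ep^{18}$, $\ep^{10}$ and $\ep^4$. Dividing them by $\tau\to k\tau_*$ gives $\det\hat Q$, the determinant of the restriction of $\hat Q$ to $c=0$, and the coefficient of $c^2$ in $\hat Q$. The error in Proposition \ref{pend} is $O(\delta\ep^{-b})=o(\ep^{18})$, and $g$ has a non-zero limit. Hence the new torsion is regular.
\end{proof}

\section{Periodic solutions of elliptic type}\label{s5}

From now on the bodies are labelled so that $m_1\ge m_2\ge\cdots$. Each added body is then lighter than the system that precedes it. Theorem \ref{main} will follow from the next result.

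\begin{theorem}\label{adm}
For every $N\ge3$ and $D\ge4$ there are admissible solutions of order $D$ for which the ratio of the largest to the smallest mutual distance is arbitrarily large.
\end{theorem}

We first show how (A3) is recovered. For a periodic function $f$, let $f_n$ denote its $n$-th Fourier coefficient.

\begin{lemma}\label{mom}
Let $m<M$ and let $p'$ be a positive integer. Consider a sequence of $(T',p'/k')$-periodic solutions of the $(N+1)$-body problem, with $\ep\to0$ and $k'\asymp\ep^{-3}$. Assume that $T'\to T_*>0$ and that, uniformly, $\ep^2\tilde X\to r_0$ and $\tilde q_j'\to q_j^*$. Assume also that the $T_*$-periodic functions $\mathsf S=\sum m_j(q_j^*)^2$ and $\mathsf J=\sum m_j|q_j^*|^2$ satisfy
$$
\mathsf S_{p'}\ne0,\qquad\mathsf S_{-p'}=\mathsf J_{-p'}=0.
$$
Then these solutions satisfy (A3), with exponent $k'$, when $k'$ is large.
\end{lemma}

\begin{proof}
After a rotation tending to the identity, $\tilde X=R(1+\eta)$, where $R>0$, the function $\eta$ has zero mean and $\|\eta\|_\infty\to0$. Let $\Omega=2\pi p'/(k'T')$, which is $O(\ep^3)$. The equation for $X$ is
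$$
\ddot X=-\frac{M+m}M\sum_jm_j\frac{X-q_j'}{|X-q_j'|^3}.
$$
We expand it in powers of $q_j'/X$ and use $\sum m_jq_j'=0$. In the rotating frame,
$$
\ddot\eta+2i\Omega\dot\eta=\text{const}+O(\ep^6\|\eta\|_\infty)
-\frac{M+m}{MR^5}\Big(\frac38\mathsf S+\frac34\mathsf J+\frac{15}8\overline{\mathsf S}+o(1)\Big).
$$
The operator on the left has a uniformly bounded inverse on periodic functions with zero mean. Hence $\|\eta\|_\infty=O(\ep^{10})$ and
$$
\eta_{-p'}=\frac{M+m}{MR^5}\Big(\frac{T_*}{2\pi p'}\Big)^2\Big(\frac{15}8\,\overline{\mathsf S_{p'}}+o(1)\Big)\asymp\ep^{10}.
$$
Since $X^{k'}=R^{k'}e^{2\pi ip't/T'}(1+\eta)^{k'}$, we obtain
$$
\frac1{T'R^{k'}}\int_0^{T'}X^{k'}dt=k'\eta_{-p'}+O(\ep^{14})\asymp\ep^7.
$$

Relative to the total centre of mass, the last body is at $MX/(M+m)$ and the others are at $q_j'-mX/(M+m)$. In the first integral of (A3), normalized by $(MR/(M+m))^{k'}$, the last body thus contributes a term of exact order $\ep^7$. The others contribute $O((m/M+o(1))^{k'})$, which is exponentially small. So this integral does not vanish. The second integrand in (A3) equals $\frac{mM}{M+m}\tilde X^2+O(1)$, and its integral does not vanish either.
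\end{proof}

\begin{proof}[Proof of Theorem \ref{adm}]
The case $N=3$ is Proposition \ref{three} below. Assume the result for $N$ bodies and fix $D$. Let $n_*$ be the number of vectors $n\in\mathbb Z^d$ with $0<|n|\le D$. Take an admissible solution $q$ of order $\max(D_0,2n_*D)$ and apply Proposition \ref{step}. Put $p'=2p$. Since $\rho'$ is continuous, positive and of exact order $\ep^3$, for every large odd $k'$ we can choose $\ep$ with $\rho'=p'/k'$. The resulting solutions satisfy (A2).

To obtain (A3) we use Lemma \ref{mom}, with $T_*=kT$ and $q_j^*=e^{i\alpha}q_j$. With respect to the period $kT$, the harmonics of $\mathsf S$ are congruent to $2p$ modulo $k$, and those of $\mathsf J$ are multiples of $k$. The odd number $k>1$ does not divide $4p$, so $\mathsf S_{-2p}=\mathsf J_{-2p}=0$. Up to a non-zero factor, $\mathsf S_{2p}$ is the second integral in (A3) for $q$. The lemma applies.

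It remains to arrange (A1). Call $k'$ \emph{bad} if $\langle n',k'\sigma'\rangle\in\mathbb Z$ for some $n'=(n,n_\xi,n_w,n_0)$ with $0<|n'|\le D$. Recall that $k'\rho'=p'$ is an integer. By \eqref{newexp},
$$
k'\sigma_w'-p'\asymp\ep^3,\qquad k'\sigma_\xi'-p'\asymp\ep^4,\qquad k'\sigma_0'\asymp\ep^{k-2}.
$$
These three orders are positive and distinct. So $n=0$ is impossible when $k'$ is large. For $n\ne0$, \eqref{newexp} shows that a bad $k'$ satisfies
$$
\operatorname{dist}\big(k'\langle n,k\sigma\rangle+p'\langle n,\beta\rangle,\ \mathbb Z\big)=o(1).
$$
If $n_*+1$ consecutive odd numbers are all bad, two of them share the same $n$. Their difference $j$ satisfies $0<j\le2n_*$ and
$$
\operatorname{dist}(\langle jn,k\sigma\rangle,\mathbb Z)=o(1).
$$
But $0<|jn|\le2n_*D$, so the left-hand side takes finitely many values, all positive by (A1) for $q$. This is a contradiction for large $k'$.

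Thus infinitely many odd $k'$ are not bad, and the large ones give admissible solutions of order $D$. The ratio of their mutual distances grows like $\ep^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
An admissible solution of order four is periodic with period $kT$. Over this period its exponents are $k\sigma$ and its matrix of Birkhoff coefficients is $k\,\partial_I^2a$. By (A1) and (A2) it is elliptic and KAM stable. The ratios of distances in Theorem \ref{adm} are invariant under isometries, rescalings and time shifts, so there are infinitely many distinct solutions.
\end{proof}

\section{Explicit computations for three bodies}\label{s6}

The induction cannot start from two bodies, because the Kepler problem is degenerate. Instead we continue a pair of circular motions. Solutions of this lunar type are classical, and the point is to verify (A1)--(A3).

\begin{proposition}\label{three}
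Let $m_3<m_1+m_2$ and $D\ge4$. For every large odd $k$ there is an admissible solution of order $D$ with $\rho=2/k$. The ratio of its mutual distances tends to infinity with $k$.
\end{proposition}

\begin{proof}
The manifold $\mathcal M_2$ consists of the direct horizontal Kepler states. We use Poincar\'e coordinates $(\lambda_1,\Lambda_1,u)$ on it, near $\Lambda_1=1$, $u=0$. Put $\Gamma_1=|u|^2$, so that $C_1=\Lambda_1-\Gamma_1$, and add the third body by Lemma \ref{node}. Write $z=(u,\xi,w)$ and $I=(\Gamma_1,\Gamma,Z)$.

\medskip
\emph{Averaging.} Fix a large integer $s$. We average over $\lambda_1$ and then over $\lambda$, up to a remainder $O(\ep^{5s})$. Both are one-frequency problems. The frequencies are of orders $1$ and $\ep^3$, so the generators are $O(\ep^6)$ and $O(\ep^3)$. In the scaled variables, $W$ is replaced by a function independent of $\lambda_1$ and $\lambda$, of the form
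$$
\overline W+\ep^9F_*+O(\ep^{10}).
$$
Here $\overline W$ is the double average, and $\ep^9F_*$ is the second order term produced by the quadrupole $l=2$ in the second averaging. Only the brackets in $u$ and $w$ contribute to $F_*$, because $\lambda_1$ has been removed and the outer brackets carry a factor $\ep$.

The averaged Hamiltonian is even in $w$ and invariant under $z\mapsto e^{i\alpha}z$. So it has no terms of odd degree in $z$, and its quadratic part is
\begin{equation}\label{quad}
\nu_1\Gamma_1+\nu_2\Gamma+\nu_3Z+\operatorname{Re}(fu\bar\xi).
\end{equation}

Let $\mu_1$, $a_1$ and $e$ be the reduced mass, the semi-major axis and the eccentricity of the binary. Let $\mathbf p$ and $\mathbf j$ be its unit pericentre and normal vectors. The mean squares of the coordinates along the axes of its ellipse are $a_1^2(1+4e^2)/2$ and $a_1^2(1-e^2)/2$. Hence the mean of the quadrupole term over $\lambda_1$ is
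\begin{equation}\label{single}
-\frac{m_3\mu_1a_1^2}{4|X|^3}\Big(1-6e^2+15e^2(\mathbf p\cdot\mathbf n)^2-3(1-e^2)(\mathbf j\cdot\mathbf n)^2\Big).
\end{equation}
By \eqref{avg}, its mean over $\lambda$ is the classical Lidov--Kozai function
\begin{equation}\label{double}
-\frac{W_0}{16}\,\frac{\Lambda^3}{G^3}\Big((2+3e^2)(3\cos^2\iota-1)+15e^2\sin^2\iota\cos2g_1\Big),
\qquad W_0=\frac{m_3\mu_1a_1^2}{r_0^3\Lambda^6},
\end{equation}
where $g_1$ is the angle from the node to $\mathbf p$.

\medskip
\emph{The exponents.} We evaluate at $\Lambda_1=L=1$. There $W_0\asymp\ep^6$ and $e^2=2\Gamma_1-\Gamma_1^2$, and the outer mean motion is $\Omega=\kappa\ep^3$. By \eqref{inc}, the quadratic part of \eqref{double} in $z$ is
$$
-\tfrac34W_0\big(\Gamma_1+\ep\Gamma-(1+\ep)Z\big).
$$

To find the contribution of $F_*$, set $\xi=0$ in \eqref{single}. There are no linear terms in $(u,w)$. To leading order in $\ep$, the quadratic terms which depend on $\lambda$ are
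$$
-\tfrac{15}4W_0\,\Gamma_1\cos2(\lambda+\arg u)-\tfrac34W_0\,Z\cos2(\lambda+\arg w).
$$
In the frame rotating with $\lambda$, a term $\gamma J\cos2(\lambda+\vartheta)$ gives the oscillator $J(\Omega+\gamma\cos2\vartheta')$, whose frequency is $\sqrt{\Omega^2-\gamma^2}$. Its second order contribution is therefore $-\gamma^2J/(2\Omega)$. The contribution of $\ep^9F_*$ to $\nu_2$ is $O(\ep^{10})$, because $\hat\Gamma=\ep\Gamma$.

The term $l=3$ of \eqref{W} changes sign when the binary is turned by $\pi$. Its average is thus odd in $u$, and in \eqref{quad} it contributes only to $f$. The terms $l\ge4$ are $O(\ep^{10})$. Altogether $f=O(\ep^{17/2})$ and, up to $O(\ep^{10})$,
\begin{equation}\label{nus}
\nu_1=-\frac34W_0-\frac{225}{32}\frac{W_0^2}\Omega,\qquad
\nu_2=-\frac34\ep W_0,\qquad
\nu_3=\frac34(1+\ep)W_0-\frac9{32}\frac{W_0^2}\Omega.
\end{equation}

A unitary change of $(u,\xi)$ by an angle $O(\ep^{5/2})$ removes $f$. It depends on $(\Lambda_1,L)$ and is completed by a correction of $\lambda_1,\lambda$. It modifies $\nu_1,\nu_2$ by $O(\ep^{11})$, and it is $O(\ep^2)$-close to the identity in the scaled variables. From \eqref{nus}, for an integer vector $n\ne0$,
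\begin{equation}\label{comb}
\sum n_j\nu_j\asymp
\begin{cases}
\ep^6&\text{if }n_1\ne n_3,\\
\ep^7&\text{if }n_1=n_3\ne n_2,\\
\ep^9&\text{if }n_1=n_2=n_3.
\end{cases}
\end{equation}

The Hamiltonian is now the sum of a function $h(\Lambda_1,\Lambda,I)$, quartic terms in $z$ with zero mean, and $O(|z|^5+\ep^{5s})$. Put $\theta=\lambda_1-\lambda$ and replace $z$ by $ze^{i\lambda}$. The momenta conjugate to $\theta$ and $\lambda$ are $A=\Lambda_1$ and $C=\Lambda_1+\Lambda-\Gamma_1-\Gamma-Z$. On the energy level $h(1,\ep^{-1},0)$ we take $\theta$ as time. This gives a Hamiltonian \eqref{model} without the pair $(\varphi,y)$, with $\delta=\ep^s$, $c=C-1-\ep^{-1}$ and
$$
\rho=\frac{\partial_\Lambda h}{\nu}\asymp\ep^3,\qquad\sigma_j=\rho+\frac{\nu_j}\nu,\qquad
\nu=\partial_{\Lambda_1}h-\partial_\Lambda h\asymp1.
$$
If $\sum n_j\ne0$ then $\langle n,\sigma\rangle\asymp\ep^3$. Otherwise one of the first two cases of \eqref{comb} applies. So (H1) holds.

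\medskip
\emph{The torsion.} By implicit differentiation, $\nu Q$ is the restriction of the Hessian of $h$ to the tangent space $\mathcal T$ of its level set. We use $(L,\hat\Gamma,\Gamma_1,Z)$ as coordinates on $\mathcal T$, where
$$
d\Lambda_1=O(\ep^2)\,dL+O(\ep^6)\cdot(d\hat\Gamma,d\Gamma_1,dZ).
$$
To leading order in $\ep$, the part of \eqref{double} which depends only on the actions is $-W_0/16$ times
$$
(1-\hat\Gamma)^{-3}\big(4+12\Gamma_1-12Z-6\Gamma_1^2-48\Gamma_1Z+6Z^2+\dots\big).
$$
Divide the row of $L$ in the restricted Hessian by $\ep^2$ and the other rows by $\ep^6$. The limit is block triangular. One diagonal block is $-3\kappa$, and the other is a non-zero multiple of
$$
\begin{pmatrix}4&3&-3\\3&-1&-4\\-3&-4&1\end{pmatrix},
$$
whose determinant is $4$.

On $\mathcal T\cap\{dC=0\}$ we eliminate $d\hat\Gamma=dL+O(\ep)$. The second block becomes the lower right $2\times2$ submatrix, whose determinant is $-17$. On $\mathcal T\cap\{dI=0\}$ only the first block remains. Hence the three determinants which define regularity, computed for $Q$, are bounded below in modulus by a power of $\ep$ that does not depend on $s$.

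\medskip
\emph{Conclusion.} For $s$ large, Proposition \ref{pend} gives a continuous family of elliptic horizontal $(T,\rho)$-periodic solutions satisfying (A2), with $0<\rho\asymp\ep^3$ and $\sigma_j-\rho=\nu_j/\nu+O(\ep^{10})$. For every large odd $k$ choose $\ep$ with $\rho=2/k$. By \eqref{comb}, for $0<|n|\le D$ the number $\langle n,k\sigma\rangle-2\sum n_j$ is of exact order $\ep^3$, $\ep^4$ or $\ep^6$. It is not an integer, and (A1) holds.

Finally, $\ep^2\tilde X\to r_0$, and the binary converges to a circular motion making one turn in the limit period. So $\mathsf J$ is constant and $\mathsf S$ is a non-zero multiple of the second harmonic. Lemma \ref{mom}, with $p'=2$, gives (A3).
\end{proof}

\begin{remark}
The terms of first order in $W_0$ in \eqref{nus} add up to zero. This is Herman's resonance \cite{AA}. It is broken by the coefficients $225/32$ and $9/32$, which are the classical corrections to the motions of the lunar perigee and node. The first of them goes back to Clairaut.
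\end{remark}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{normal}]
Since $1$ is not a multiplier, the implicit function theorem continues the reduced closed orbit to an analytic family, parametrized by the energy and by $C$. The same continuation can be made in the planar problem, so by uniqueness the family is horizontal. Letting the rotations act, we obtain a four-dimensional invariant manifold $\Sigma$ foliated by tori. If $T$ is not the least period of the reduced orbit, we pass to the corresponding finite covering.

The manifold $\Sigma$ is symplectic. Indeed, its tangent space is the generalized eigenspace for the eigenvalue $1$ of the linearized time-$T$ flow composed with the rotation by $-2\pi\rho$. On $\Sigma$ the functions $H_N$ and $C$ are independent commuting integrals, and $C$ generates a free circle action. The Liouville--Arnold theorem gives action-angle variables $(\theta,A;\psi,C)$, and the angles can be chosen as stated on the initial torus.

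The multipliers are simple. So the symplectic normal bundle of $\Sigma$ is a sum of invariant planes, and $\varrho=\pm\Id$ on each of them. The Floquet solutions give a symplectic frame, invariant under rotations and analytic in the parameters, in which the linearized flow turns each plane uniformly. The equivariant Darboux--Weinstein theorem extends these data to canonical coordinates in which
$$
H_N=h_0(A,C)+\sum_jh_j(A,C)|u_j|^2+O(|u|^3).
$$
Two Birkhoff steps normalize the terms of degree three and four. Their divisors are bounded away from zero for $(A,C)$ near the initial value. Their generators are independent of $\psi$ and invariant under $\varrho$, so the symmetries are preserved.
\end{proof}

\begin{proof}[Proof of Lemma \ref{node}]
Write $w=\sqrt Z\,e^{-i\vartheta}$ and define small angles $\iota_1,\iota_2\ge0$ by
$$
C_1\sin\iota_1=G\sin\iota_2,\qquad C_1(1-\cos\iota_1)+G(1-\cos\iota_2)=Z.
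$$
About the horizontal axis of longitude $\vartheta$, rotate $\mathsf v$ by $\iota_1$ and the horizontal Kepler state $(\lambda,\Lambda,\xi)$ by $-\iota_2$. The total angular momentum is then vertical and equal to $C_1+G-Z$. Formula \eqref{inc} is the law of cosines, and the action of $\varrho$ is clear.

As a function of $\iota_1$, $Z$ is even and analytic, with leading term $\frac12C_1(1+C_1/G)\iota_1^2$. Hence $\iota_1/\sqrt Z$ and $\iota_2/\sqrt Z$ are analytic in $(Z,C_1,1/G)$, including at $Z=0$ and at $1/G=0$. Since $1/G=\ep/(L-\hat\Gamma)$, both rotations are analytic in the scaled variables and in $\ep$.

Consider a state with vertical angular momentum $J$, rotated by a variable angle $\iota'$ about the horizontal axis of variable longitude $\vartheta$. The Liouville form increases by the pairing of the angular momentum with the infinitesimal rotation, which is $J(\cos\iota'-1)\,d\vartheta$. The two contributions add up to $-Z\,d\vartheta=Z\,d\arg w$. So the map is symplectic for $w\ne0$, and also at $w=0$ by continuity. The dimensions agree, and so it is a local diffeomorphism.

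Finally, $X$ is $\ep^{-2}$ times a non-vanishing analytic function of the scaled variables. The term of index $l$ in \eqref{W} is homogeneous of degree $-l-1$ in $X$ and is a polynomial of degree $l$ in the $q_j$. The two rotations above depend on $\mathsf v$ only through $C_1$. This proves the assertions on $W$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AA} K. Abdullah and A. Albouy, On a strange resonance noticed by M. Herman, \emph{Regul. Chaotic Dyn.} 6 (2001), 421--432.
\bibitem{ACS} A. Albouy, H. E. Cabral and A. A. Santos, Some problems on the classical $n$-body problem, \emph{Celestial Mech. Dynam. Astronom.} 113 (2012), 369--375.
\bibitem{AKN} V. I. Arnold, V. V. Kozlov and A. I. Neishtadt, \emph{Mathematical Aspects of Classical and Celestial Mechanics}, 3rd ed., Springer, 2006.
\bibitem{BFM} I. Baldom\'a, E. Fontich and P. Mart\'in, Whiskered parabolic tori in the planar $(n+1)$-body problem, arXiv:1812.01286.
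\bibitem{BO} A. Boscaggin and R. Ortega, Periodic solutions of a perturbed Kepler problem in the plane: from existence to stability, \emph{J. Differential Equations} 261 (2016), 2528--2551.
\bibitem{CP} L. Chierchia and G. Pinzari, The planetary $N$-body problem: symplectic foliation, reductions and invariant tori, \emph{Invent. Math.} 186 (2011), 1--77.
\bibitem{HW} X. Hu and L. Wu, Moeckel's stability conjectures for circular relative equilibria and regimes of elliptic instability in the planar four-body problem, arXiv:2612.05960.
\bibitem{KS} T. Kapela and C. Sim\'o, Rigorous KAM results around arbitrary periodic orbits for Hamiltonian systems, \emph{Nonlinearity} 30 (2017), 965--986.
\bibitem{Kud} E. A. Kudryavtseva, Relatively-periodic solutions of planetary systems with satellites and systems with slow and fast variables, arXiv:1201.6356.
\bibitem{Mey} K. R. Meyer, \emph{Periodic Solutions of the $N$-Body Problem}, Lecture Notes in Math. 1719, Springer, 1999.
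\bibitem{Moe} R. Moeckel, Linear stability of relative equilibria with a dominant mass, \emph{J. Dynam. Differential Equations} 6 (1994), 37--51.
\bibitem{Mon} R. Montgomery, \emph{Four Open Questions for the $N$-Body Problem}, Cambridge University Press, 2024.
\bibitem{Rob99} G. E. Roberts, Spectral instability of relative equilibria in the planar $n$-body problem, \emph{Nonlinearity} 12 (1999), 757--769.
\bibitem{Rob07} G. E. Roberts, Linear stability analysis of the figure-eight orbit in the three-body problem, \emph{Ergodic Theory Dynam. Systems} 27 (2007), 1947--1963.
\end{thebibliography}

\end{document}
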